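# Cowsik's question in three variables over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every field $k$ we give an explicit prime ideal of $k[x,y,z]$ whose symbolic Rees algebra is not Noetherian. It stays prime, with the same property, in $k[[x,y,z]]$. Three variables is the least possible number. We also give such a monomial prime in four variables over every field, so the analogue of the Goto–Watanabe conjecture fails in every dimension above three. Finally, we exhibit a weighted projective plane whose blow-up at a general point has no curve of negative self-intersection other than the exceptional curve.

## 1. Introduction

For a prime ideal $P$ of a Noetherian domain $A$, put $P^{(n)}=P^nA_P\cap A$ and $R_s(P)=\bigoplus_{n\ge0}P^{(n)}$. Cowsik [Co] asked whether $R_s(P)$ is Noetherian when $A$ is a polynomial ring or a regular local ring. He was motivated by set-theoretic complete intersection curves, and curves in three-space are the first nontrivial case.

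### Previous results

* In characteristic zero, Roberts [Ro] gave a counterexample in three variables. Goto, Nishida and Watanabe [GNW] gave counterexamples among monomial curves $(t^a,t^b,t^c)$. Their algebras become Noetherian in positive characteristic.
* Goto and Watanabe conjectured that in positive characteristic every monomial curve in three-space has a Noetherian symbolic Rees algebra (see [ST, §1]). Cutkosky [Cu] proved this when the blow-up of $\mathbb P(a,b,c)$ at a general point contains a *negative curve*. This means an irreducible, non-exceptional curve with strictly negative self-intersection.
* Sannai and Tanaka [ST] found a counterexample over every field in **twelve** variables, and in six variables over algebraically closed fields. They note that Roberts's method, which uses curves with several branches, can be adapted to fields that are not algebraic over a finite field.
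* Kurano [Ku] found a **non-prime** ideal of $k[x,y,z]$ whose symbolic Rees algebra is non-Noetherian exactly when $\operatorname{char}k\ne2,3$.
* The existence of negative curves is studied in [KM, CK]. González Anaya, González and Karu [GGK] found blow-ups of toric surfaces of Picard number one without negative curves. Their toric surfaces are not weighted projective planes.

### New results

Let $k$ be a field of characteristic $p\ge0$. Put
$$N=3\ \text{ if } p\in\{0,2\},\qquad N=2p\ \text{ if $p$ is odd},\qquad L=2N,$$
and
$$a=\tfrac12L^2(L^2+L+1),\quad b=\tfrac12L^2(L^2-L+1),\quad c=L^2+1,\quad e=L^4+L^2+1 .$$

**Theorem A.** *Let $P$ be the prime ideal of the curve*
$$(x,y,z)=(t^a+t^{a+1},\ t^b,\ t^c)$$
*in $k[x,y,z]$ or in $k[[x,y,z]]$. Then $R_s(P)$ is not Noetherian.*

**Theorem B.** *Let $P$ be the prime ideal of the monomial curve*
$$(x,y,z,w)=(t^a,\ t^b,\ t^c,\ t^e)$$
*in $k[x,y,z,w]$ or in $k[[x,y,z,w]]$. Then $R_s(P)$ is not Noetherian.*

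Over $\mathbb F_2$, for example, the two curves are
$$(t^{774}+t^{775},\,t^{558},\,t^{37})\qquad\text{and}\qquad(t^{774},\,t^{558},\,t^{37},\,t^{1333}).$$

In at most two variables every prime is principal or maximal, so its symbolic and ordinary powers agree. A counterexample remains one after adjoining variables. We obtain a complete answer to Cowsik's question for polynomial and power series rings.

**Corollary.** *For any field $k$, all primes of $k[x_1,\dots,x_n]$ have Noetherian symbolic Rees algebras if and only if $n\le2$. The same holds for $k[[x_1,\dots,x_n]]$.*

Theorem B also gives monomial counterexamples in every dimension $n\ge4$. Repeating an exponent replaces $P$ by $(P,u)$ for a new variable $u$, and setting $u=0$ maps $R_s((P,u))$ onto $R_s(P)$.

The last theorem shows that Cutkosky's negative curve criterion does not cover all monomial curves in three-space.

**Theorem C.** *Over an algebraically closed field of characteristic $0$ or $166861$, the blow-up of*
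$$\mathbb P(79^2,\ 4225^2,\ 166914^2)$$
*at a point of its open torus has no negative curve. The three weights are pairwise coprime.*

To my knowledge, Theorem A gives the first prime counterexamples in three variables over finite fields and their algebraic closures. It also gives the first in $k[[x,y,z]]$ with $k$ algebraically closed of positive characteristic. Theorem B gives the first monomial curves with this property in positive characteristic, and Theorem C gives the first weighted projective plane of its kind.

I do not settle the Goto–Watanabe conjecture for monomial curves in three-space. Also, [GGK] counts curves of self-intersection zero as negative. Theorem C concerns the strict notion used in [Ku], and its proof produces a curve of self-intersection zero in characteristic $166861$.

### Method

Section 2 proves an interpolation theorem for one triangle. Its setting is that of Kurano [Ku] and Inagawa–Kurano [IK]: formal functions along a binomial curve, here of self-intersection zero. Building the characteristic into the example is in the spirit of Totaro [To]. An exact factorization computes the obstruction and handles all characteristics, including $2$ and $3$.

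The triangle does not define a weighted projective plane, so it does not directly give a prime ideal. Section 3 realizes it by a non-monomial valuation on a regular local ring. The conclusion then follows from the analytic spread argument of Ooishi [Oo] and Huneke [Hu]. Section 4 is independent of the rest.

## 2. An interpolation theorem

Let $B=k[\xi^{\pm1},\eta^{\pm1}]$ and $\mathfrak m=(\xi-1,\eta-1)$. Write $\chi^{(i,j)}=\xi^i\eta^j$. Let $\Delta$ be the triangle with vertices
$$O_-=(-\tfrac12,\tfrac1L),\qquad O_+=(\tfrac12,-\tfrac1L),\qquad O=(0,1).$$

**Theorem 2.1.** *Let $n\ge0$ be an integer and let $0\ne g\in\mathfrak m^n$. Suppose the Newton polygon of $g$ lies in $o+\rho\Delta$, where $o\in\mathbb R^2$ and $\rho\ge0$. Then $\rho\ge n$. If $\rho=n$, then $o\in\mathbb Z^2$ and $g$ is a scalar multiple of $\chi^o(1-\eta)^n$.*

### 2.1. Three rings

Put
$$v=1-\eta,\qquad X=\frac{v}{1-\xi},\qquad Y=\frac{\xi v}{1-\xi},\qquad s=XY .$$
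Then $\eta=1-X+Y$. We regard $S=k[[X,Y]]$ as a subring of $k(\xi)[[v]]$. The order of an element of $S$ equals its $v$-adic order. Expanding at $\xi=0$ and at $\xi=\infty$ embeds $S$ in $k[[\xi,v]]$ and in $k[[\xi^{-1},v]]$.

The completed semigroup rings of the cones of $\Delta$ at $O_-$ and $O_+$ are
$$\Lambda_-=\Big\{\sum_{i\ge0}\xi^{i}\varphi_i(\eta):\ \varphi_i\text{ has exponents in }[-\tfrac iN,\ 2i-\tfrac iN]\Big\}\subset k[[\xi,v]],$$
$$\Lambda_+=\Big\{\sum_{i\ge0}\xi^{-i}\varphi_i(\eta):\ \varphi_i\text{ has exponents in }[\tfrac iN,\ 2i+\tfrac iN]\Big\}\subset k[[\xi^{-1},v]].$$
Here the $\varphi_i$ are Laurent polynomials. Each of the two intervals contains $2i+1$ integers if $N\mid i$, and $2i$ integers otherwise.

**Proposition 2.2.** *If the two expansions of $F\in S$ lie in $\Lambda_-$ and $\Lambda_+$ respectively, then $F$ is constant.*

We need two lemmas.

**Lemma 2.3.** *Let $H$ be a form of degree $m$ in $X,Y$. If $H$ is congruent modulo $v^{m+1}$ to an element of $\Lambda_-$, then every monomial $X^iY^j$ of $H$ satisfies $j\ge i$, with equality only if $N\mid i$. The same holds for $\Lambda_+$ with $i\ge j$.*

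*Proof.* We have $X^iY^j=\xi^jv^m/(1-\xi)^m$. Let $j$ be the least exponent of $Y$ in $H$. The coefficient $\varphi_j$ of the given element of $\Lambda_-$ then vanishes to order exactly $m$ at $\eta=1$.

A nonzero Laurent polynomial supported on $l$ consecutive integers vanishes at $1$ to order at most $l-1$. Hence $m\le2j$, with equality only if $N\mid j$. The argument at $\xi=\infty$ is the same. ∎

Let $\lambda=1+s-s^2+\cdots\in\mathbb Z[[s]]$ be the solution of $\lambda^2-\lambda=s$ with constant term $1$. The key identity is
$$\eta=(1+Y/\lambda)(\lambda-X).$$
It lets us define $\tau\in S$ in two ways:
$$\tau=\eta^{-1}s^N(1+Y/\lambda)^2=\eta\,s^N(\lambda-X)^{-2}.$$
The leading form of $\tau$ is $s^N$. Also put
$$\psi=(1+4s)\lambda^{-2N}.$$

**Lemma 2.4.** *There are $\tau_-\in\Lambda_-$ and $\tau_+\in\Lambda_+$ with*
$$\tau_-\equiv\tau,\qquad \tau_+\equiv\psi\tau\pmod{v^{4N}}.$$

*Proof.* For $i\ge2N$, the intervals defining $\Lambda_\pm$ contain at least $4N$ consecutive integers. Every power series in $v$ is therefore congruent modulo $v^{4N}$ to a permitted coefficient $\varphi_i$. So it suffices to check the coefficients with $i<2N$.

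*At $\xi=0$.* A monomial $X^lY^j$ contributes to the coefficient of $\xi^i$ only if $i\ge j$, and it contributes a multiple of $v^{l+j}$. The series $\eta\tau=s^N(1+Y/\lambda)^2$ consists of $s^N$ and of monomials with $N\le l<j$.

Its coefficient of $\xi^i$ therefore vanishes for $i<N$. It is a polynomial in $\eta$ of degree at most $2N$ for $i=N$, and at most $2i-1$ for $i>N$. After division by $\eta$, the exponents lie in $[-1,2N-1]$ for $i=N$, and in $[-1,2i-2]$ for $N<i<2N$. These are permitted.

*At $\xi=\infty$.* Put
$$H=\psi\tau/\eta=\psi s^N(\lambda-X)^{-2}\in s^Nk[[s,X]].$$
A monomial $X^lY^j$ contributes to the coefficient of $\xi^{-i}$ only if $i\ge l$. Hence $H=\sum_{i\ge N}\xi^{-i}h_i(\eta)$, where $h_i$ is a polynomial of degree at most $2i$.

We may set $\eta=0$ in $k[\eta][[\xi^{-1}]]$. This gives
$$X=\frac1{1-\xi},\qquad s=\frac{\xi}{(1-\xi)^2},\qquad \lambda=\frac{\xi}{\xi-1},$$
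and therefore $(\lambda-X)^2=1+4s$ and $s/\lambda^2=\xi^{-1}$. Thus $H|_{\eta=0}=\xi^{-N}$, so $h_i(0)=0$ for $i>N$.

The exponents of $\eta h_i$ consequently lie in $[1,2N+1]$ for $i=N$, and in $[2,2i+1]$ for $N<i<2N$. These are permitted. ∎

*Proof of Proposition 2.2.* If $p\ne2$, then $\psi=1+(4-2N)s+\cdots$, and $4-2N\ne0$ in $k$. If $p=2$, then $\psi=\lambda^{-6}=1+s^2+\cdots$. So in all cases
$$\psi=1+\kappa s^\epsilon+\cdots,\qquad \kappa\ne0,\quad \epsilon<N,$$
where $\epsilon=2$ if $p=2$, and $\epsilon=1$ otherwise.

For $j\ge1$, let $q_j$ be the largest power of $p$ dividing $j$, with $q_j=1$ if $p=0$. Put
$$\mu(j)=Nj+\epsilon q_j,\qquad \kappa_j=(j/q_j)\,\kappa^{q_j}\in k^\times .$$
In $k((\xi))[[v]]$ and $k((\xi^{-1}))[[v]]$ respectively, Lemma 2.4 gives
$$\tau_-=\tau\big(1+O(v^{2\epsilon+1})\big),\qquad \tau_+=\tau\big(1+\kappa s^\epsilon+O(v^{2\epsilon+1})\big).$$
Raise these first to the power $q_j$ and then to the power $j/q_j$. We get
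$$\tau_-^j\equiv\tau^j,\qquad \tau_+^j\equiv\tau^j+\kappa_js^{\mu(j)}\pmod{v^{2\mu(j)+1}}.\tag{1}$$

The choice of $N$ ensures two facts.

1. *$N$ never divides $\mu(j)$.* For odd $p$, the integer $\epsilon q_j$ is odd and $N$ is even. Otherwise $\epsilon q_j$ is a power of $2$ and $N=3$.
2. *The function $\mu$ is injective.* This is clear for $p=0$. For $p>0$, exactly one of $N$ and $\epsilon$ is divisible by $p$. Hence $q_j$ is also the largest power of $p$ dividing $\mu(j)$. So $\mu(j)$ determines $q_j$, and then $j$.

Suppose $F$ is not constant. We may assume that its constant term is zero. For a polynomial $\Pi=\sum_{j\ge1}\gamma_jT^j$ over $k$, put
$$M(\Pi)=\min\{\mu(j):\gamma_j\ne0\},\qquad D(\Pi)=\operatorname{ord}\big(F-\Pi(\tau)\big),$$
with $M(0)=\infty$.

Start with $\Pi=0$, and suppose $D(\Pi)<2M(\Pi)$. By (1), the elements $F-\Pi(\tau_\pm)\in\Lambda_\pm$ are congruent to $F-\Pi(\tau)$ modulo $v^{D(\Pi)+1}$. By Lemma 2.3, the leading form of $F-\Pi(\tau)$ is $\gamma s^{Nj}$ for some $j\ge1$. Replace $\Pi$ by $\Pi+\gamma T^j$.

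Each such step strictly increases $D$, so the exponents $j$ that we add are distinct. Hence $M$ is finite after the first step and never increases. After finitely many steps we reach $\Pi\ne0$ with $D(\Pi)\ge2M$, where $M=M(\Pi)$.

Let $H$ be the part of degree $2M$ of $F-\Pi(\tau)$, possibly zero. By fact 2 there is a unique $j$ with $\mu(j)=M$. By (1),
$$F-\Pi(\tau_-)\equiv H,\qquad F-\Pi(\tau_+)\equiv H-\gamma_j\kappa_js^M\pmod{v^{2M+1}}.$$
By fact 1 and Lemma 2.3, the monomial $s^M$ occurs in neither right-hand side. This contradicts $\gamma_j\kappa_j\ne0$. ∎

### 2.2. Proof of Theorem 2.1

Assume $\rho\le n$. Write $g=(1-\eta)^lg_1$ with $g_1(\xi,1)\ne0$. The Newton segment of $1-\eta$ lies in $\Delta$ and meets all three sides. Comparing support functions in the three normal directions shows that $l\le\rho$ and that the Newton polygon of $g_1$ lies in $o+(\rho-l)\Delta$.

We also have $g_1\in\mathfrak m^{n-l}$. So $g_1(\xi,1)$ is divisible by $(1-\xi)^{n-l}$, while its exponents lie in an interval of length $\rho-l$. Hence $\rho=n$. If $l=n$, the theorem follows.

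Suppose $l<n$, and replace $(g,n)$ by $(g_1,n-l)$. Now $n>0$, and $g(\xi,1)$ is a unit of $k[\xi^{\pm1}]$ times $(1-\xi)^n$. In particular, both vertices $o+nO_\pm$ are lattice points that occur in $g$. Replace $g$ by $g^L$ and $n$ by $Ln$, and multiply by a monomial. We may then assume $o=0$.

Consider
$$F=(1-\eta)^n/g\in k(\xi)[[v]].$$
After division by $\chi^{nO_\pm}$, the numerator lies in $\Lambda_\pm$ and the denominator is a unit of $\Lambda_\pm$. So the two expansions of $F$ lie in $\Lambda_-$ and $\Lambda_+$.

Since $g\in\mathfrak m^n$, the quotient $g/(1-\xi)^n$ lies in $k[\xi^{\pm1}][[X]]$. It is a unit there, by the description of $g(\xi,1)$. Hence
$$F=\sum_{m\ge n}Q_m(\xi)X^m$$
for some Laurent polynomials $Q_m$.

The coefficient of $v^m$ in $F$ is $Q_m/(1-\xi)^m$. It is regular at $\xi=0$ and $\xi=\infty$, because the expansions of $F$ lie in $\Lambda_\pm$. So $Q_m$ is a polynomial of degree at most $m$, and $Q_mX^m$ is a form in $X,Y$. Thus $F$ is a nonconstant element of $S$, contradicting Proposition 2.2. ∎

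## 3. Proofs of Theorems A and B

### 3.1. Reduction to the complete case over an infinite field

Let $A$ be any of the rings in the two theorems, and let $R$ be the power series ring in the same variables over $\bar k$. The map $A\to R$ is flat.

The parametrization embeds $A/P$ in $k[t]$ or $k[[t]]$, which is a finite $A$-module because $z\mapsto t^c$. Tensoring with $R$ embeds $R/PR$ in $\bar k[[t]]$. So $PR$ is the prime ideal of the same parametrization.

By flatness, $P^{(n)}R$ is $PR$-primary [Ma, Theorem 23.2]. It agrees with $(PR)^n$ after localization at $PR$, so it equals $(PR)^{(n)}$. Finite generation of $R_s(P)$ therefore implies that of $R_s(PR)$.

We may thus assume that $k$ is infinite and work in the power series ring $R$. We treat both theorems together, writing $r$ for the height of $P$:

* **Case A:** $r=2$ and $R=k[[x,y,z]]$.
* **Case B:** $r=3$ and $R=k[[x,y,z,w]]$.

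### 3.2. A valuation

Put $d=L^2$ and $\theta=Ne$. Then
$$a+b=cd,\qquad e=a+b+1,\qquad abe=d\theta^2.\tag{2}$$
Define lattice vectors
$$m_1=\big(-\tfrac12(L^2+L),\ 1-L^2-L^3\big),\qquad m_2=\big(-\tfrac12(L^2-L),\ -1+L^2-L^3\big),$$
$$m_3=(-1,-2L),\qquad m_4=m_1+m_2=d\,m_3 .$$
Direct multiplication gives
$$(L^2-L+1)m_1-\tfrac12L^2m_4=L(O_--O),$$
$$(L^2+L+1)m_2-\tfrac12L^2m_4=L(O_+-O).$$
Dividing by $L\theta=\frac12L^2e$, we obtain
$$\frac{m_1}a-\frac{m_4}e=\frac{O_--O}\theta,\qquad \frac{m_2}b-\frac{m_4}e=\frac{O_+-O}\theta .$$
So the triangle $\Delta_0$ with vertices $m_1/a,\ m_2/b,\ m_4/e$ is a translate of $\theta^{-1}\Delta$. It contains $m_3/c=(m_1+m_2)/(a+b)$.

We now define a continuous $k$-algebra map $\Phi:R\to C[[t]]$. In both cases,
$$\Phi(y)=t^b\chi^{m_2},\qquad \Phi(z)=t^c\chi^{m_3}.$$

*Case A.* Take $C=B$ and $\mathfrak n=\mathfrak m$, and set
$$\Phi(x)=t^a\chi^{m_1}(1+t).$$
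Define $w=xy-z^d\in R$. By (2), $\Phi(w)=t^e\chi^{m_4}$.

*Case B.* Take $C=B[W]$ and $\mathfrak n=(\mathfrak m,W)$, and set
$$\Phi(x)=t^a\chi^{m_1}(1+Wt^{\theta-a-b}),\qquad \Phi(w)=t^e\chi^{m_4}.$$
Define $u=xy-z^d\in R$. Then $\Phi(u)=Wt^\theta\chi^{m_4}$.

In both cases, reducing $\Phi$ modulo $\mathfrak n$ gives the parametrization of the curve. Hence
$$P=\Phi^{-1}(\mathfrak n[[t]]).$$
Put $\nu(f)=\operatorname{ord}_t\Phi(f)$ and $I_D=\{f\in R:\nu(f)\ge D\}$.

Call $x^iy^jz^lw^hu^g$ a *standard monomial* if $l<d$, where $g=0$ in Case A. Its *weight* is its value under $\nu$, namely $ia+jb+lc+he+g\theta$. The ring $R$ is free with basis $1,z,\dots,z^{d-1}$ over $k[[x,y,w]]$ in Case A, and over $k[[x,y,w,u]]$ in Case B. So every element of $R$ has a unique expansion in standard monomials.

The vectors $(m_1,a),(m_2,b),(m_4,e)$ are linearly independent, and $d\,(m_3,c)=(m_1,a)+(m_2,b)$. Therefore the images of distinct standard monomials have distinct monomials in $\xi,\eta,W,t$ as their lowest terms. No cancellation can occur among these, so $\nu(f)$ is the least weight in the expansion of $f$.

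Counting standard monomials of weight less than $D$ and using (2), we get
$$\operatorname{length}(R/I_D)\sim\frac{d}{abe\,\theta^{r-2}}\cdot\frac{D^{r+1}}{(r+1)!}=\frac{D^{r+1}}{(r+1)!\,\theta^r}\qquad(D\to\infty).\tag{3}$$

**Lemma 3.1.** *For every system of parameters $f_0,\dots,f_r$ of $R$,*
$$\operatorname{length}R/(f_0,\dots,f_r)\ \ge\ \theta^{-r}\,\nu(f_0)\cdots\nu(f_r).$$

*Proof.* Replacing one $f_i$ by a power multiplies both sides by the exponent. So we may assume that all $\nu(f_i)$ equal one number $D$. The ideal $Q=(f_0,\dots,f_r)$ then satisfies $Q^i\subset I_{iD}$ for all $i$. By (3), its multiplicity is at least $D^{r+1}/\theta^r$. This multiplicity equals $\operatorname{length}(R/Q)$, since $R$ is Cohen–Macaulay. ∎

**Lemma 3.2.** *For every $n\ge1$ we have $P^{(n)}\subset I_{n\theta}$. Moreover,*
$$\dim_k\frac{P^{(n)}}{P^{(n)}\cap I_{n\theta+1}}\ \le\ \begin{cases}1&\text{in Case A,}\\ n+1&\text{in Case B.}\end{cases}$$

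*Proof.* Let $f\in P^{(n)}$, and choose $f'\notin P$ with $f'f\in P^n$. The module $(C/\mathfrak n^n)[[t]]$ has a finite filtration whose quotients are free over $(C/\mathfrak n)[[t]]=k[[t]]$. Since $\Phi(f')$ is nonzero modulo $\mathfrak n$, it is a nonzerodivisor on this module. Hence every coefficient of $\Phi(f)$ lies in $\mathfrak n^n$.

Suppose $D=\nu(f)\le n\theta$. Write the coefficient of $t^D$ in $\Phi(f)$ as
$$\sum_{0\le g\le D/\theta}W^gG_g,\qquad G_g\in B,$$
where only $g=0$ occurs in Case A. Then $G_g\in\mathfrak m^{n-g}$.

This coefficient comes from the standard monomials of weight $D$. So the Newton polygon of $G_g$ lies in
$$g\,m_4+(D-g\theta)\Delta_0,$$
which is a translate of $(D/\theta-g)\Delta$.

Some $G_g$ is nonzero, so Theorem 2.1 gives $D=n\theta$. It also confines each $G_g$ to a space of dimension at most one that does not depend on $f$. Both assertions follow. ∎

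### 3.3. The contradiction

Suppose $R_s(P)$ is Noetherian. Then there is $n\ge1$ such that $J=P^{(n)}$ satisfies $J^i=P^{(ni)}$ for all $i$. In particular, $\operatorname{depth}R/J^i=1$ for all $i\ge1$.

Burch's inequality [Bu] says that the analytic spread of $J$ is at most
$$\dim R-\inf_i\operatorname{depth}R/J^i=r.$$
As $k$ is infinite, $J$ has a reduction $Q=(f_1,\dots,f_r)$.

The ring $R/Q$ is Cohen–Macaulay of dimension one, with $P$ as its only minimal prime. The ideal $QR_P$ is a parameter ideal and a reduction of $P^nR_P$, so $\operatorname{length}(R_P/QR_P)=n^r$.

The ring $R/P\subset k[[t]]$ contains $t^{e-1}$ and $t^e$, the images of $z^d$ and $w$. So its normalization is $k[[t]]$, and the multiplicity of $z$ on $R/P$ is $c$. The associativity formula for multiplicities [Ma, Theorem 14.7] now gives
$$\operatorname{length}R/(z,f_1,\dots,f_r)=c\,n^r.\tag{4}$$

The space of forms of degree $h$ in $r$ variables over $k$ has dimension $h+1$ in Case A and $\binom{h+2}2$ in Case B. For large $h$ this exceeds the bound of Lemma 3.2 for $P^{(nh)}$. Hence there is a nonzero form $\Psi$ of degree $h$ with
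$$\nu\big(\Psi(f_1,\dots,f_r)\big)>nh\theta .$$
After a $k$-linear change of the $f_i$ and a rescaling of $\Psi$, we may assume that $\Psi$ is monic in its last variable. Then
$$\big(z,f_1,\dots,f_{r-1},\Psi(f_1,\dots,f_r)\big)=(z,f_1,\dots,f_{r-1},f_r^{\,h}).$$
By (4), this ideal has colength $hcn^r$. By Lemmas 3.1 and 3.2, its colength is strictly greater than
$$\theta^{-r}\cdot c\cdot(n\theta)^{r-1}\cdot nh\theta=hcn^r .$$
This contradiction proves Theorems A and B. ∎

## 4. Proof of Theorem C

We construct a curve of self-intersection zero in positive characteristic and then specialize from characteristic zero. This strategy is used in [GGK] in characteristic $2$.

Reset the notation, and put
$$p=166861,\qquad n=53,\qquad m=p+n=166914,\qquad \alpha=79,\qquad \beta=4225 .$$
The number $p$ is prime, the integers $\alpha,\beta,m$ are pairwise coprime, and $\alpha\beta=2m-n$. We first work in characteristic $p$.

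**The surface.** The vectors
$$v_0=(-2,-1),\qquad v_1=(1,\,3121),\qquad v_2=(8925287,\,-4462669)$$
satisfy
$$\det(v_1,v_0)=\alpha^2,\qquad \det(v_0,v_2)=\beta^2,\qquad \det(v_2,v_1)=m^2 .$$
So they generate $\mathbb Z^2$, satisfy $m^2v_0+\beta^2v_1+\alpha^2v_2=0$, and span the fan of $\mathbb P=\mathbb P(m^2,\beta^2,\alpha^2)$.

Let $D_0$ be the boundary divisor of $v_0$, and put $D=\alpha\beta D_0$. Since $D_0^2=m^2/(\alpha\beta)^2$, we have $D^2=m^2$.

Let $\xi,\eta$ be the torus coordinates. Let $\pi:Z\to\mathbb P$ be the blow-up at $(1,1)$, with exceptional curve $E$. All points of the torus give isomorphic blow-ups. The class
$$\mathcal N=\pi^*D-mE$$
satisfies $\mathcal N^2=0$. We show that it is nef.

**The curve.** Let $u$ be a coordinate on $\mathbb P^1$, and put $T=u^n$ and $U=u^p$. Define $\varphi:\mathbb P^1\to Z$ by
$$\xi=-\frac{T(1+U)^2}{(1+TU)^2},\qquad \eta=\frac{U(1-T)^2}{(1+T)(1+U)(1+TU)} .$$

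At a point of $\mathbb P^1$, put $\omega=(\operatorname{ord}\xi,\operatorname{ord}\eta)$. The local intersection number with $\pi^*D_0$ is the coefficient of $v_0$ when $\omega$ is written in the generators of a cone of the fan that contains it. This coefficient is $\det(v_1,\omega)/\alpha^2$ on the cone $\langle v_1,v_0\rangle$, and $\det(\omega,v_2)/\beta^2$ on the cone $\langle v_0,v_2\rangle$.

The table lists all points with $\omega\ne0$. It uses the identity $1+U=(1+u)^p$. The rows are disjoint: if $u^n=\pm1$ and $u^m=-1$, then $u^p=\mp1$, so $u=\mp1$, which is impossible because $m$ is even.

| Points | Number | $\omega$ | Cone | Coefficient of $v_0$ |
|---|---|---|---|---|
| $u^m=-1$ | $m$ | $(-2,-1)$ | $\langle v_0\rangle$ | $1$ |
| $u=0,\infty$ | $2$ | $(n,p)$ | $\langle v_1,v_0\rangle$ | $1448/\alpha^2$ |
| $u^n=1$ | $53$ | $(0,2)$ | $\langle v_1,v_0\rangle$ | $2/\alpha^2$ |
| $u^n=-1,\ u\ne-1$ | $52$ | $(0,-1)$ | $\langle v_0,v_2\rangle$ | $8925287/\beta^2$ |
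| $u=-1$ | $1$ | $(2p,-p-1)$ | $\langle v_0,v_2\rangle$ | $415376/\beta^2$ |

We have
$$2\cdot1448+53\cdot2=38\,\alpha,\qquad 52\cdot8925287+415376=109948\,\beta,$$
$$38\,\beta+109948\,\alpha=8846442=nm.$$
Therefore
$$\deg\varphi^*\pi^*D=\alpha\beta\Big(m+\frac{38}\alpha+\frac{109948}\beta\Big)=(\alpha\beta+n)m=2m^2.\tag{5}$$

Next put
$$G=(1+T)(1+TU^2)+4TU=(1+TU)^2+T(1+U)^2 .$$
This is a polynomial in $u$ of degree $2m$, and
$$1-\xi=\frac{G}{(1+TU)^2},\qquad 1-\eta=\frac{G}{(1+T)(1+U)(1+TU)} .$$
The two expressions for $G$ show that it vanishes at no finite point of the table. So the scheme-theoretic preimage of $(1,1)$ in $\mathbb P^1$ is $\{G=0\}$, and
$$\deg\varphi^*E=2m.\tag{6}$$

By (5) and (6), the irreducible curve $\Gamma=\varphi(\mathbb P^1)$ satisfies $\mathcal N\cdot\Gamma=0$. The surface $Z$ is $\mathbb Q$-factorial of Picard number two, so the orthogonal complement of the nonzero isotropic class $\mathcal N$ is $\mathbb R\mathcal N$. Thus $\Gamma$ is numerically a multiple of $\mathcal N$, and the multiple is positive by (5). An irreducible curve of self-intersection zero is nef, so $\mathcal N$ is nef.

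**Conclusion.** Consider an effective divisor on $\mathbb P$ that is numerically equivalent to $\delta D$ and has multiplicity $\mu$ at $(1,1)$. Nefness of $\mathcal N$ gives
$$\delta m\ge\mu.\tag{7}$$
Its strict transform therefore has self-intersection $\delta^2m^2-\mu^2\ge0$. This proves the theorem in characteristic $p$.

Vanishing to order at least $\mu$ at $(1,1)$ imposes linear conditions with integer coefficients on the weighted forms of a given degree. A nonzero solution in characteristic zero gives a primitive integer solution, and hence a nonzero solution modulo $p$. So (7), and with it the theorem, also holds in characteristic zero. ∎
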